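\documentclass{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\w}{\mathsf{w}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Spherical functions and quadratic twists in degree six]{Spherical functions on a double cover and quadratic twists in degree six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a symplectic automorphic representation of $\GL_6$ over a number field with $L(1/2,\pi)\neq0$. We prove that polynomially many quadratic twists of $\pi$ have nonzero central value, and that infinitely many of them have prescribed components at any given finite set of large primes.
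\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $F$ be a number field with ring of adeles $\A$. We call an automorphic representation $\pi$ of $\GL_6(\A)$ \emph{symplectic} if it is an isobaric sum of pairwise distinct unitary cuspidal representations $\pi_i$ such that each $L(s,\pi_i,\wedge^2)$ has a pole at $s=1$. For $d\in F^\times/F^{\times2}$, let $\chi_d$ be the associated quadratic character and $\Nm(d)$ the norm of its conductor. We study the set
\[
\cD(\pi)\coloneqq\{d\in F^\times/F^{\times2}\colon L(1/2,\pi\otimes\chi_d)\neq0\}.
\]

\begin{thmA}
Let $\pi$ be a symplectic automorphic representation of $\GL_6(\A)$ with $L(1/2,\pi)\neq0$.
\begin{enumerate}
\item There is $\delta>0$ such that $\#\{d\in\cD(\pi)\colon\Nm(d)\le Q\}\ge Q^\delta$ for all large $Q$.
\item There is a finite set of places $S_0$ with the following property. Let $S\supseteq S_0$ be finite, and for $v\in S$ let $a_v\in F_v^\times/F_v^{\times2}$, with $a_v=1$ for $v\in S_0$. Then infinitely many $d\in\cD(\pi)$ have image $a_v$ at every $v\in S$.
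\end{enumerate}
\end{thmA}

Replacing $\pi$ by a twist, we see that $\cD(\pi)$ is either empty or polynomially large. Nothing is assumed about the archimedean components of $\pi$, its ramification or its temperedness. For instance, Theorem A applies to
\begin{itemize}
\item the product $\prod_{i=1}^3L(1/2,\tau_i\otimes\chi_d)$ for three distinct cuspidal representations $\tau_i$ of $\mathrm{PGL}_2(\A)$, such as those of three Maass forms;
\item $L(1/2,\tau_1\times\mathrm{Ad}(\tau_2)\otimes\chi_d)$, whenever the functorial product \cite{KS} is cuspidal;
\item $L(1/2,\Sym^5f\otimes\chi_d)$, for a holomorphic newform $f$ with trivial character and without complex multiplication \cite{NT}.
\end{itemize}

Nonvanishing of quadratic twists is understood for $\GL_2$ by work of Waldspurger \cite{Wal} and Friedberg--Hoffstein \cite{FH}. For $\GL_3$ it was treated by Bump--Friedberg--Hoffstein \cite{BFH04} and Chinta--Diaconu \cite{CD}, by way of a first moment. For cusp forms on $\GL_4$, Radziwi\l\l--Yang \cite{RY} obtain nonvanishing in the larger family of all Dirichlet twists. In degree six, the first moment of quadratic twists is comparable to the sixth moment of quadratic Dirichlet $L$-functions, and we compute no moment. Theorems producing many nonzero twists from a single one are known for holomorphic forms through congruences and $p$-adic interpolation, see Ono--Skinner \cite{OS} and Kriz--Nordentoft \cite{KN}. Those methods rely on the algebraicity of the central values.

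Our starting point is the failure of local uniqueness. Corato-Zanarella \cite{CZ} proved Hironaka's conjecture that the spherical functions of symmetric forms of size $r$ form a free Hecke module of rank $4^r$. Following Jacquet, he points to a double cover as the object that should govern this module; see also Chen--Li \cite{CL}. For symmetric forms and double covers alike, a rank larger than one deprives global zeta integrals of an Euler product, and so obscures their arithmetic content. We show that it can also be a source of arithmetic information.

We work on the double cover of $\mathrm{Sp}_6$. An unramified principal series has four spherical Whittaker functions, one for each symmetric form of size one over $F_v$. The local functional equation of our zeta integral is therefore a $4\times4$ matrix, and we prove that none of its entries vanishes. This forces nonvanishing to spread from one square class to all the others. In rank one, the corresponding phenomenon is that a form of half-integral weight supported on finitely many square classes is a theta series \cite{Vig,GPS}.

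The zeta integral is the one by which Bump--Ginzburg \cite{BG} represented the spin $L$-function of $\mathrm{GSp}_6$. Bump--Friedberg--Hoffstein \cite{BFH96} applied it on the double cover to Eisenstein series, in order to study twists of $\GL_3$. We apply it to the cusp forms obtained by the descent of Ginzburg--Rallis--Soudry \cite{GRS}. The resulting Dirichlet series is a cuspidal relative of the multiple Dirichlet series of type $D_4$ in \cite{DGH,DW}. A related triple convolution appears in \cite{KK}.

The method has two limitations. It does not produce the first nonzero twist, so the hypothesis $L(1/2,\pi)\neq0$ is not replaced by a condition on root numbers. It also does not seem to extend to degree eight, where $D_4$ becomes an affine root system.

\subsection{Strategy and structure of the paper}
Descent attaches to $\pi$ a cuspidal representation $\sigma$ of the double cover of $\mathrm{Sp}_6$. It has Whittaker coefficients $W_d$ indexed by $d\in F^\times/F^{\times2}$, and $W_d\neq0$ implies $d\in\cD(\pi)$. The zeta integral is a sum $\sum_d\Lambda_d(s)$ of Mellin transforms of the $W_d$, and has a functional equation under $s\mapsto-s$.

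Fix a large prime $v$ and a class $a\in F_v^\times/F_v^{\times2}$. There is a local vector $e_a$ for which only those $d$ in the class $a$ contribute when $\Re s\gg0$. When $\Re s\ll0$, the functional equation expresses the same function as a sum over \emph{all} $d$, with the terms in the class $b$ weighted by a local factor $\gamma_{b,a}(s)$. If no $d$ in the class $a$ had $W_d\ne0$, the second sum would vanish identically. Since $\gamma_{b,a}\neq0$, this would force all $W_d$ to vanish. An effective form of this argument finds $d$ ramified at $v$ with $\Nm(d)\le q_v^{O(1)}$, which gives the count.

In Section \ref{sec:exchange} we relate a Fourier coefficient of $\sigma$ to the $W_d$. In Section \ref{sec:local} we use spherical functions to bound $\gamma_{b,a}$ from below. In Section \ref{sec:global} we study the global zeta integral, and in Section \ref{sec:proof} we prove Theorem A.

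\subsection{Notations}
\subsubsection*{Fields}
Fix a nontrivial character $\psi$ of $F\backslash\A$, and use self-dual additive measures. At a finite place $v$ we write $\cO$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the residue cardinality, and we give $\cO^\times$ multiplicative volume $1$. The image of $d$ in $F_v^\times/F_v^{\times2}$ is $d_v$. For an algebraic group $R$ we put $[R]=R(F)\backslash R(\A)$.

\subsubsection*{Groups}
Let $G=\mathrm{Sp}_6$. For $u\in\GL_3$ and $B\in\Sym_3$, put
\[
m(u)=\begin{pmatrix}u&\\&u^{-\intercal}\end{pmatrix},\qquad n(B)=\begin{pmatrix}1&B\\&1\end{pmatrix},\qquad\bar n(B)=\begin{pmatrix}1&\\B&1\end{pmatrix}.
\]
Let $E_{ij}$ be the \emph{symmetric} matrix with entries $1$ in positions $(i,j)$ and $(j,i)$, and $0$ elsewhere. Let $N_3\subseteq\GL_3$ be the upper unitriangular group and $N=m(N_3)n(\Sym_3)$. We consider the characters
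\[
\psi_d(m(u)n(B))=\psi(u_{12}+u_{23}+dB_{33})
\]
of $N$. A tilde denotes the preimage in the metaplectic double cover. We lift $G(F)$, unipotent subgroups, and $K_v=G(\cO)$ for odd $v$ by their canonical splittings. The principal congruence subgroups of $K_v$ are denoted by $K(\varpi^k)$.

Let $w=E_{13}-E_{22}$, and let $H\subseteq G$ be the image of $\mathrm{SL}_2$ under
\[
\begin{pmatrix}h_1&h_2\\h_3&h_4\end{pmatrix}\longmapsto\begin{pmatrix}h_1\cdot1_3&h_2w\\h_3w&h_4\cdot1_3\end{pmatrix}.
\]
Since $w$ has odd size, $\widetilde H$ is the metaplectic cover of $\mathrm{SL}_2$. We write $T$, $N_H$, $K_H$ and $\w$ for the diagonal torus, upper unipotent subgroup, standard maximal compact subgroup and Weyl element of $H$. The group $\widetilde T$ is abelian. For a scalar $t$, the symbol $\tilde t$ denotes a lift of $m(t\cdot1_3)$. Our integrands will not depend on the lift.

\subsubsection*{Principal series of $\widetilde H$}
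The following is used both locally and globally. For a genuine unitary character $\mu$ of $\widetilde T$, let $I(\mu,s)$ be the space of smooth functions with $f(n\tilde th)=\mu(\tilde t)|t|^{s+1}f(h)$. We identify these spaces for varying $s$ with a single space $I(\mu)$ by restriction to $\widetilde K_H$. Let $\mu^*$ be the conjugate of $\mu$ by $\w$, and let
\[
M(s)\colon I(\mu,s)\to I(\mu^*,-s),\qquad M(s)f(h)=\int_{N_H}f(\w nh)\,dn
\]
be the intertwining operator. For a vector $\phi$ in a genuine representation, put $f*\phi=\int_{K_H}f(k)\,k\phi\,dk$, where $K_H$ has volume $1$.

\section{Exchange of roots}\label{sec:exchange}
\subsection{Local statements}
Consider the root subgroups
\[
X_1(x)=n(xE_{22}),\qquad X_2(x)=n(xE_{23}),\qquad X_3(x)=n(xE_{33}),
\]
\[
Y_1(y)=\bar n(yE_{23}),\qquad Y_2(y)=\bar n(yE_{33}),
\]
and put $Y=Y_1Y_2$. Let $U$ be generated by $m(N_3)$, $Y$ and the elements $n(xE_{11}+x'E_{12})$. It is the unipotent radical of a parabolic subgroup whose Levi factor $\GL_2\times\mathrm{SL}_2$ contains $H$.

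\begin{definition}
We put
\[
R_0=N_HU,\qquad R_1=m(N_3)\{n(B)\colon B_{23}=B_{33}=0\}Y_2,\qquad R_2=m(N_3)\{n(B)\colon B_{33}=0\}.
\]
Each of these groups has a character, again denoted by $\psi$, which equals $\psi(u_{12}+u_{23})$ on $m(u)$ and is trivial on all the elements $n(B)$ and $\bar n(B)$ in the group.
\end{definition}

The restriction of $\psi$ to $U$ is fixed by $H$. Indeed, it is given by pairing with the lower triangular Jordan block in $\mathfrak{gl}_3$. This block lies in $\mathfrak{so}(w)$, and $m(\mathrm{SO}(w))$ commutes with $H$.

For $i=1,2$, let $C_i=R_{i-1}\cap R_i$. The commutation relations show that $R_{i-1}=C_iY_i$ and $R_i=C_iX_i$, that $X_i$ and $Y_i$ normalize $(C_i,\psi)$, and that
\begin{equation}\label{eq:comm}
[Y_i(y),X_i(x)]\in C_i,\qquad\psi([Y_i(y),X_i(x)])=\psi(\pm xy).
\end{equation}
This is the setting for the exchange of roots in \cite[\S7.1]{GRS}.

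Let $v$ be a place, and let $L$ be an $(R_2,\psi)$-equivariant functional on a smooth representation of $\widetilde G(F_v)$. Put
\[
L'(\phi)=\int_{F_v}L(Y_2(y)\phi)\,dy,\qquad L^\flat(\phi)=\int_{F_v}L'(Y_1(y)\phi)\,dy.
\]
If $v$ is finite, \eqref{eq:comm} shows that the integrands are supported in compact sets depending only on the level of $\phi$. If $v$ is infinite, we only consider continuous $L$ for which these integrals converge absolutely and are continuous in $\phi$. The functional $L'$ is $(R_1,\psi)$-equivariant, and $L^\flat$ is $(R_0,\psi)$-equivariant.

\begin{lemma}\label{lem:sharp}
For every $\phi$ there is a vector $\phi^\sharp$ such that $L^\flat(\phi^\sharp)=L(\phi)$ for all $L$ as above. If $v$ is odd, $\psi_v$ is unramified and $\phi$ is fixed by $K(\varpi^k)$ with $k\ge1$, we may take
\begin{equation}\label{eq:sharp}
\phi^\sharp=\int_{\varpi^{-k}\cO}\int_{\varpi^{-3k}\cO}X_1(x_1)X_2(x_2)\phi\,dx_1\,dx_2.
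\end{equation}
With this choice, every $(R_0,\psi)$-equivariant functional $\ell$ satisfies
\begin{equation}\label{eq:inverse}
\ell(\phi^\sharp)=\int_{F_v}\int_{F_v}\ell(X_1(x_1)X_2(x_2)\phi)\,dx_1\,dx_2.
\end{equation}
\end{lemma}
\begin{proof}
For a Schwartz function $\varphi$, write $X_i(\varphi)=\int\varphi(x)X_i(x)\,dx$, and likewise for $Y_i$. By \eqref{eq:comm}, for suitable signs in the Fourier transforms,
\[
L'(X_2(\varphi)\phi)=L(Y_2(\hat\varphi)\phi),\qquad L^\flat(X_1(\varphi)\phi)=L'(Y_1(\hat\varphi)\phi).
\]
By \cite{DM}, or by smoothness if $v$ is finite, we can write $\phi$ as a finite sum $\sum Y_2(\hat\varphi_j)\phi_j$. Put $\phi'=\sum X_2(\varphi_j)\phi_j$ and write $\phi'=\sum Y_1(\hat\varphi'_j)\phi'_j$. Then $\phi^\sharp=\sum X_1(\varphi_j')\phi_j'$ has the required property. In the unramified case we take $\phi'=X_2(1_{\varpi^{-k}\cO})\phi$. This vector is fixed by $K(\varpi^{3k})$, which gives \eqref{eq:sharp}.

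The inner integral in \eqref{eq:inverse} defines an $(R_1,\psi)$-equivariant functional. As $\phi$ is fixed by $Y_2(\varpi^k\cO)$, \eqref{eq:comm} shows that it vanishes unless $x_2\in\varpi^{-k}\cO$. For such $x_2$, the same argument restricts $x_1$ to $\varpi^{-3k}\cO$.
\end{proof}

\subsection{Global statements}
Let $\sigma$ be the space of smooth vectors of an irreducible genuine cuspidal representation of $\widetilde G(\A)$. For $\phi\in\sigma$ and $h\in\widetilde H(\A)$, put
\[
W_d(\phi,g)=\int_{[N]}\phi(ng)\psi_d(n)^{-1}\,dn,\qquad\Psi_\phi(h)=\int_{[U]}\phi(uh)\psi(u)^{-1}\,du.
\]
The function $\Psi_\phi$ is genuine and left $H(F)$-invariant. It is rapidly decreasing because $\phi$ is.

\begin{lemma}\label{lem:gauge}
Given $\phi$ and $M>0$, there is a function $\Phi=\prod_v\Phi_v$ on $\A$ such that
\[
\int_{Y(\A)}|W_d(\phi,\tilde ty)|\,dy\le\Phi(dt^2)\qquad\text{for all }d\in F^\times,\ t\in\A^\times.
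\]
Here $\Phi_v=1_{\cO}$ for almost all $v$, $\Phi_v$ is bounded with compact support for all finite $v$, and $\Phi_v(x)\ll(1+|x|)^{-M}$ for infinite $v$. The bound is uniform for $\phi$ in a bounded set of vectors of fixed level.
\end{lemma}
\begin{proof}
All derivatives of $\phi$ are bounded. Using equivariance under the simple root groups, with integration by parts at infinity, we find that if $g$ has Iwasawa component $m(\mathrm{diag}(t_1,t_2,t_3))$, then
\[
|W_d(\phi,g)|\le\Phi'(t_1/t_2)\,\Phi'(t_2/t_3)\,\Phi'(dt_3^2).
\]
Here $\Phi'$ has the stated shape, with $M$ as large as we like, and does not depend on $d$. At each place, the Iwasawa component $(a_1,a_2,a_3)$ of $Y_1(y_1)Y_2(y_2)$ satisfies
\[
|a_1|=1,\qquad|a_2|^{-1}\asymp\max(1,|y_1|),\qquad|a_2a_3|^{-1}\asymp\max(1,|y_1|^2,|y_2|),
\]
with equalities at finite places. So the first two factors confine $y$ to a compact set at the finite places, which is $Y(\cO)$ almost everywhere, and they give decay of any order at infinity. Since $|a_3|^{-1}$ is polynomially bounded in $y$, the claim follows.
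\end{proof}

\begin{proposition}\label{prop:constant}
For $t\in\A^\times$, we have
\[
\int_{[N_H]}\Psi_\phi(n\tilde t)\,dn=|t|^{-4}\sum_{d\in F^\times}\int_{Y(\A)}W_d(\phi,\tilde ty)\,dy.
\]
\end{proposition}
\begin{proof}
The left side is the $(R_0,\psi)$-coefficient of $\phi$ at $\tilde t$. Two applications of \cite[Lemma 7.1]{GRS} turn it into
\[
\int_{Y(\A)}\int_{[R_2]}\phi(ry\tilde t)\psi(r)^{-1}\,dr\,dy.
\]
Expanding along $X_3\simeq N/R_2$, the inner integral is $\sum_{d\in F}W_d(\phi,y\tilde t)$, and $W_0=0$ by cuspidality. Moving $\tilde t$ past $y$ multiplies both coordinates of $y$ by $t^2$. The rearrangements are justified by Lemma \ref{lem:gauge}.
\end{proof}

\section{Spherical functions and the local functional equation}\label{sec:local}
In this section $v$ is an odd place at which $\psi$ is unramified, and all groups are taken over $F_v$. The letters $a,b$ denote square classes, represented by fixed elements of valuation $0$ or $1$. Implied constants are absolute.

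\subsection{Spherical Whittaker functions}
Let $\eta$ be the genuine character of the preimage of $m(\GL_3)$ given by the Weil index of the determinant. For $\alpha\in(\C^\times)^3$, let $\sigma_\alpha$ be the principal series induced from $\eta$ times the unramified character with parameters $\alpha$. Let $\phi^0$ be its spherical vector. For each $a$, the representation $\sigma_\alpha$ has a unique $\psi_a$-Whittaker functional up to scalars.

For $\varepsilon\in\{\pm1\}^3$, put $\alpha^\varepsilon=(\alpha_i^{\varepsilon_i})_i$. We define
\[
\lambda(\alpha)=\alpha_1\alpha_2\alpha_3,\qquad
c_a(\alpha)=\frac{\prod_i(1-\epsilon_aq^{-1/2}\alpha_i^{-1})}{\prod_{i\le j}(1-\alpha_i^{-1}\alpha_j^{-1})},\qquad
J_a(\alpha)=\frac{\prod_{i\le j}(1-q^{-1}\alpha_i\alpha_j)}{\prod_i(1-\epsilon_aq^{-1/2}\alpha_i)}.
\]
Here $\epsilon_a=0$ if $a$ has valuation $1$. If $a$ is a unit, then $\epsilon_a$ is a quadratic residue symbol, whose sign will play no role. Note that $J_a$ is a polynomial.

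For $\nu\in\mathbb Z^3$, let $g_\nu$ be a lift of $m(\varpi^\nu)$. Let $\delta_G$ be the modulus character of the Borel subgroup, and let $s_\nu$ be the Schur function, which we take to be $0$ unless $\nu_1\ge\nu_2\ge\nu_3$. Define genuine right $K_v$-invariant functions by
\begin{align*}
\Omega_\alpha(ng_\nu)&=\psi_0(n)\,(\eta\delta_G^{1/2})(g_\nu)\,s_\nu(\alpha),\\
W_{a,\alpha}(ng_\nu)&=\psi_a(n)\,(\eta\delta_G^{1/2})(g_\nu)\,P_a(\nu)
\end{align*}
for $n\in N$, where $P_a(\nu)=0$ if $\nu_3<0$, and otherwise
\begin{equation}\label{eq:CS}
P_a(\nu)=\sum_{\varepsilon\in\{\pm1\}^3}c_a(\alpha^\varepsilon)s_\nu(\alpha^\varepsilon).
\end{equation}
By the Weyl character formula, $P_a(\nu)$ is a linear combination of at most eight characters of $\mathrm{Sp}_6(\C)$. In particular it is a Laurent polynomial in $\alpha$, and $P_a(0)=1$.

We use the metaplectic Casselman--Shalika formula in the following form.

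\begin{proposition}\label{prop:CS}
The function $W_{a,\alpha}$ is the normalized spherical $\psi_a$-Whittaker function with parameter $\alpha$. For $\alpha$ in a nonempty open set, on which we may assume $|\lambda(\alpha)|<1$, we have the absolutely convergent integral
\begin{equation}\label{eq:Jacquet}
\int_{\Sym_3}\Omega_\alpha(\w\,n(B))\,\psi(-yB_{33})\,dB=J_a(\alpha)\qquad\text{for }y\in a\cO^{\times2}.
\end{equation}
\end{proposition}
\begin{proof}
See \cite{BFH91} for units $a$, and \cite{Szp} for the extension to all square classes. In the Casselman--Shalika method, $a$ enters only through the rank one integral for the long root, which is $(1-q^{-1}\alpha_i^2)/(1-\epsilon_aq^{-1/2}\alpha_i)$. The method gives a sum over the whole Weyl group, and summing first over $S_3$ yields \eqref{eq:CS}.

By Shintani's formula, $\Omega_\alpha$ is obtained by applying the normalized Whittaker functional of $\GL_3$ to the spherical section induced from the Siegel parabolic. Conjugation by $\w$ preserves $m(N_3)$ and its character. So \eqref{eq:Jacquet} is the Jacquet integral of $\phi^0$ divided by the Jacquet integral $\prod_{i<j}(1-q^{-1}\alpha_i\alpha_j^{-1})$ for $\GL_3$, and this quotient is $J_a(\alpha)$.
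\end{proof}

The parameters that occur globally will satisfy
\begin{equation}\label{eq:LRS}
q^{-\vartheta}\le|\alpha_i|\le q^{\vartheta},\qquad\vartheta\coloneqq\tfrac12-\tfrac1{37}.
\end{equation}
In this range no $\alpha_i^{\pm1}\alpha_j^{\pm1}$ equals $q$. So $\sigma_\alpha$ is irreducible, by the Hecke algebra correspondence with $\mathrm{SO}_7$ in \cite{GS} and the usual criterion for unramified principal series. We then write $W_a$ for the Whittaker functional with $W_a(\phi^0)=1$.

\subsection{The matrix of the functional equation}
Let $\mu$ be a genuine unitary character of $\widetilde T$ which is trivial on $T\cap K_v$. For $\phi\in\sigma_\alpha$ and $\Re s\ge1$, put
\[
\zeta_b(\mu,s,\phi)=\int_{F_v^\times}W_b(\tilde t\phi)\,\mu(\tilde t)^{-1}|t|^{s-5}\,d^\times t,\qquad Z_b(\mu,s,\cdot)=\zeta_b(\mu,s,\cdot)^\flat.
\]
This makes sense because $T$ normalizes $(R_2,\psi)$. The function $h\mapsto Z_b(\mu,s,h\phi)$ belongs to $I(\mu,-s)$. Since $\delta_G^{1/2}(\tilde t)=|t|^6$, we have
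\begin{equation}\label{eq:unram}
Z_b(\mu,s,\phi^0)=\sum_{j\ge0}P_b(j,j,j)\,(\xi_\mu q^{-s-1})^j=1+O(q^{1/2-\Re s}),
\end{equation}
where $\xi_\mu=(\eta/\mu)(\tilde\varpi)$ has absolute value $1$.

Let $h_a$ be the characteristic function of $a\cO^{\times2}$. Its Fourier transform $\hat h_a(x)=\int h_a(y)\psi(-xy)\,dy$ is supported on $\varpi^{-2}\cO$, so $X_3(\hat h_a)\phi^0$ is fixed by $K(\varpi^4)$.

\begin{definition}
We put $e_a=(X_3(\hat h_a)\phi^0)^\sharp$, using \eqref{eq:sharp} with $k=4$.
\end{definition}

As $W_b(\tilde tX_3(\hat h_a)\phi^0)=h_a(bt^2)W_b(\tilde t\phi^0)$, Lemma \ref{lem:sharp} gives
\begin{equation}\label{eq:dualbasis}
Z_b(\mu,s,e_a)=\begin{cases}1&\text{if }b=a,\\0&\text{otherwise.}\end{cases}
\end{equation}
The vector $e_a$ is a linear combination of translates $n(B)\phi^0$ with $B\in\varpi^{-12}\Sym_3(\cO)$. The coefficients do not depend on $\alpha$ and have total mass $q^{O(1)}$. In particular, $e_a$ is fixed by $K(\varpi^{24})$.

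Let $f_v\in I(\mu^{-1})$ be the section of level $\varpi^{24}$ such that $\int_{K_H}f(k)f_v(k)\,dk=f(1)$ for all $f\in I(\mu)$ of that level. Then $Z_b(\mu,s,f_v*e_a)=Z_b(\mu,s,e_a)$.

Recall that on the spherical section $f^0\in I(\mu^{-1})$ we have
\begin{equation}\label{eq:GK}
M(s)f^0=\frac{1-\omega q^{-2s-1}}{1-\omega q^{-2s}}f^0,
\end{equation}
where $\omega$ depends on $\mu$ and has absolute value $1$. On a section of bounded level, the integral defining $M(s)$ is a finite sum plus a geometric tail of ratio $\omega q^{-2s}$. So the values of $(1-\omega q^{-2s})M(s)f_v$ on $K_H$ are Laurent polynomials in $q^{-s}$ of bounded degree, with coefficients of size at most $q^{O(1)}$.

\begin{definition}
For $\Re s\le-1$, we put
\[
\gamma_{b,a}(s)=(1-\omega q^{-2s})\,Z_b(\mu^*,-s,M(s)f_v*e_a).
\]
\end{definition}

\begin{theorem}\label{thm:local}
There are absolute constants $q_0$ and $A$ with the following property. If $q\ge q_0$ and $\alpha$ satisfies \eqref{eq:LRS}, then for all square classes $a,b$ and all $\tau\ge9$,
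\[
q^{-A\tau}\le\max_{\Re s=-\tau}|\gamma_{b,a}(s)|\le q^{A\tau}.
\]
\end{theorem}
\begin{proof}
We use the variable $z=\xi_{\mu^*}q^{s-1}$, so that $1-\omega q^{-2s}=1-\omega'q^{-2}z^{-2}$ with $|\omega'|=1$. Since $e_a$ is a fixed combination of translates of $\phi^0$, we can compute $\gamma_{b,a}$ from the function $W_{b,\alpha}$ alone. This defines it for every $\alpha\in(\C^\times)^3$ and small $z$. We will show that it is rational in $z$, compute its residues for generic $\alpha$, and then estimate a weighted sum of these residues for all $\alpha$.

\emph{Step 1: rationality.} Put $D(z)=\prod_\varepsilon(1-\lambda(\alpha^\varepsilon)z)$. Fix $g\in\widetilde G$. If $t$ has large valuation $j$, then \eqref{eq:CS} gives
\[
W_{b,\alpha}(\tilde tg)=\eta(\tilde t)|t|^6\sum_\varepsilon c_b(\alpha^\varepsilon)\lambda(\alpha^\varepsilon)^j\,\Omega_{\alpha^\varepsilon}(g).
\]
Hence $D(z)\zeta_b(\mu^*,-s,g\phi^0)$ is a Laurent polynomial in $\alpha$ and $z$. For generic $\alpha$,
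\begin{equation}\label{eq:polar}
\lim_{z\to1/\lambda(\alpha)}(1-\lambda(\alpha)z)\,\zeta_b(\mu^*,-s,g\phi^0)=c_b(\alpha)\Omega_\alpha(g).
\end{equation}
The operations leading from $\zeta_b$ to $\gamma_{b,a}$ involve only finitely many translates of $\phi^0$, by matrices with entries in $\varpi^{-O(1)}\cO$, and have total mass $q^{O(1)}$. Therefore
\begin{equation}\label{eq:rational}
\gamma_{b,a}=\mathcal N(\alpha,z)/D(z),
\end{equation}
where $\mathcal N$ is a Laurent polynomial of bounded degree with coefficients of size at most $q^{O(1)}$. It is invariant under the Weyl group acting on $\alpha$. Under \eqref{eq:LRS} we have $|D(z)|\asymp1$ on the circle $|z|=q^{-\tau-1}$, and the upper bound follows.

\emph{Step 2: the residues.} We claim that, for generic $\alpha$,
\begin{equation}\label{eq:residue}
\lim_{z\to1/\lambda(\alpha)}(1-\lambda(\alpha)z)\,\gamma_{b,a}=\mathrm{vol}(a\cO^{\times2})\,\bigl(1-\omega'q^{-2}\lambda(\alpha)^2\bigr)\,c_b(\alpha)J_a(\alpha),
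\end{equation}
where the volume is additive. Both sides are rational in $\alpha$, so we may take $\alpha$ in the open set of Proposition \ref{prop:CS}. The pole then lies at a point $s_0$ with $\Re s_0>1$, where the integral defining $M(s_0)$ converges.

Write $\Omega_\alpha(g\phi^0)=\Omega_\alpha(g)$ and extend linearly. By \eqref{eq:polar}, the function $h\mapsto\Omega_\alpha^\flat(he_a)$ lies in $I(\mu^*,s_0)$. We move $M(s_0)$ from $f_v$ to this function by adjunction, and use the defining property of $f_v$. The left side of \eqref{eq:residue} becomes $(1-\omega'q^{-2}\lambda(\alpha)^2)c_b(\alpha)\ell(e_a)$, where
\[
\ell(\phi)=\int_{N_H}\int_Y\Omega_\alpha(y\,\w\,n\,\phi)\,dy\,dn.
\]
The functional $\ell$ is $(R_0,\psi)$-equivariant, because $H$ normalizes $(U,\psi)$. As $\w^{-1}\bar n(B)\w=n(-wBw)$, it is the integral of $\Omega_\alpha(\w\,n(B)\phi)$ over the span of $E_{11}$, $E_{12}$ and $w$. Passing to $e_a$ adds the directions $E_{22}$ and $E_{23}$ by \eqref{eq:inverse}, and the operator $X_3(\hat h_a)$ adds the direction $E_{33}$. These six matrices form a basis of $\Sym_3(\cO)$. Thus
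\[
\ell(e_a)=\int_{\Sym_3}\hat h_a(B_{33})\,\Omega_\alpha(\w\,n(B))\,dB=\mathrm{vol}(a\cO^{\times2})J_a(\alpha)
\]
by \eqref{eq:Jacquet}. This proves \eqref{eq:residue}. The residues at the other seven poles follow by symmetry.

\emph{Step 3: a sum of residues.} Let $\mathcal R(\alpha)$ be the sum of the residues of $z^3\gamma_{b,a}\,dz$ in $\C^\times$. It is minus the sum of the residues at $0$ and $\infty$, so it is a Laurent polynomial in $\alpha$ by \eqref{eq:rational}. Put
\[
\theta_k(\alpha)=\sum_\varepsilon(\lambda^{k-4}c_bJ_a)(\alpha^\varepsilon).
\]
By the Weyl character formula, this is a Weyl invariant Laurent polynomial. Step 2 shows that
\begin{equation}\label{eq:sumres}
\mathcal R(\alpha)=-\mathrm{vol}(a\cO^{\times2})\bigl(\theta_0(\alpha)-\omega'q^{-2}\theta_2(\alpha)\bigr)
\end{equation}
for generic $\alpha$, and hence for all $\alpha$.

Since $\prod_{i\le j}\alpha_i\alpha_j=\lambda(\alpha)^4$, we have
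\[
(\lambda^{k-4}c_bJ_a)(\alpha)=\frac{\lambda(\alpha)^k}{\prod_{i\le j}(1-\alpha_i\alpha_j)}\cdot J_a(\alpha)\prod_i(1-\epsilon_bq^{-1/2}\alpha_i^{-1}).
\]
Fix $\vartheta<r_1<r_2<r_3<1/2$, and consider the torus $|\alpha_i|=q^{r_i}$ as $q\to\infty$. At each $\alpha^\varepsilon$, the factor after the dot is $1+o(1)$. Each factor $1-y$ of the denominator has absolute value $(1+o(1))\max(1,|y|)$.

For $k=0$, it follows that the term $\varepsilon=(-1,-1,-1)$ is $1+o(1)$ and that the other terms are $o(1)$. For $k=2$, the factors with $i=j$ show that every term is $O(1)$. So
\[
\theta_0=1+o(1),\qquad\theta_2=O(1)
\]
uniformly on this torus. By invariance, the same holds on the eight tori $|\alpha_i|=q^{\pm r_i}$. By the maximum principle in each variable, it holds whenever $q^{-r_i}\le|\alpha_i|\le q^{r_i}$, and in particular under \eqref{eq:LRS}. Now \eqref{eq:sumres} gives $|\mathcal R(\alpha)|\gg q^{-1}$ for large $q$.

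Finally, $2\pi i\,\mathcal R(\alpha)$ is the difference of the integrals of $z^3\gamma_{b,a}\,dz$ over the circles $|z|=q^{\pm2}$, on which $|D(z)|\gg1$. So some coefficient of $\mathcal N(\alpha,\cdot)$ has size at least $q^{-O(1)}$. Cauchy's inequality on the circle $|z|=q^{-\tau-1}$ gives the lower bound.
\end{proof}

\section{The global zeta integral}\label{sec:global}
\subsection{Descent}
We say that an irreducible genuine cuspidal representation $\sigma$ \emph{lifts to} $\pi$ with respect to $\psi$ if, for almost all $v$, we have $\sigma_v\simeq\sigma_\alpha$ with $\{\alpha_i^{\pm1}\}$ the Satake parameter of $\pi_v$. Conventions for the Weil index $\eta$ differ by a quadratic character, which in Section \ref{sec:local} affects only the signs $\epsilon_a$. We fix the convention for which the next statement holds with the character $\psi_1$.

\begin{theorem}[{\cite[Theorems 3.1 and 11.2]{GRS}}]\label{thm:GRS}
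Let $\pi$ be symplectic. Then $L(1/2,\pi)\neq0$ if and only if there is an irreducible genuine cuspidal representation $\sigma$ of $\widetilde G(\A)$ which lifts to $\pi$ with respect to $\psi$ and on which $W_1\neq0$.
\end{theorem}

From now on, $\pi$ is as in Theorem A and $\sigma$ is as in Theorem \ref{thm:GRS}. Put
\[
\cD(\sigma)=\{d\in F^\times/F^{\times2}\colon W_d\neq0\text{ on }\sigma\}.
\]
With respect to $\psi(d\,\cdot)$, the representation $\sigma$ lifts to $\pi\otimes\chi_d$. The corresponding character of $N$ is conjugate to $\psi_d$ by a rational diagonal matrix. A second application of Theorem \ref{thm:GRS} therefore gives
\begin{equation}\label{eq:inclusion}
1\in\cD(\sigma)\subseteq\cD(\pi).
\end{equation}

The preimage of $\prod_v\{\pm1\}$ is a compact central subgroup of $\widetilde G(\A)$, and it meets $T(F)$ in $\{\pm1\}$. So the central character of $\sigma$ extends to a genuine unitary character $\mu$ of the abelian group $T(F)\backslash\widetilde T(\A)$. We fix such a $\mu$. The character $\mu^*$ is another such extension, so everything proved below for $\mu$ also holds for $\mu^*$.

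The Satake parameters of $\pi$ satisfy \eqref{eq:LRS} by \cite{LRS}. Choose a finite set $S_0$, containing the infinite and dyadic places, such that for $v\notin S_0$:
\begin{itemize}
\item $\psi_v$ and $\mu_v$ are unramified, and $\sigma_v\simeq\sigma_\alpha$ with $\alpha$ as in \eqref{eq:LRS};
\item $q\ge q_0$, and $|Z_b(\mu,s,\phi^0)-1|\le1/2$ for all $b$ and $\Re s\ge7$, and likewise for $\mu^*$.
\end{itemize}
For a finite set $S\supseteq S_0$, write $\sigma=\sigma_S\otimes\sigma^S$. We use $\phi^0$ and $f^0$ for the spherical vectors at all the places that are not displayed.

\subsection{The Dirichlet series}
\begin{definition}
For $\phi\in\sigma$ and $\Re s>7$, we put
\begin{align*}
\Lambda_d(\mu,s,\phi)&=\frac12\int_{\A^\times}\int_{Y(\A)}W_d(\phi,\tilde ty)\,\mu(\tilde t)^{-1}|t|^{s-5}\,dy\,d^\times t,\\
\Lambda(\mu,s,\phi)&=\sum_{d\in\cD(\sigma)}\Lambda_d(\mu,s,\phi).
\end{align*}
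\end{definition}

The integral $\Lambda_d$ depends only on the square class of $d$. We insert Lemma \ref{lem:gauge}, write $|t|=|dt^2|^{1/2}$ and integrate place by place. This gives
\begin{equation}\label{eq:decay}
\Lambda_d(\mu,s,\phi)\ll\Nm(d)^{-(\Re s-5)/2},
\end{equation}
locally uniformly in $s$ and uniformly for $\phi$ in bounded sets of fixed level. There are $O(Q)$ classes with $\Nm(d)\le Q$, so the series converges absolutely. For $\Re s\ge9$, the terms with $\Nm(d)>Q$ contribute $O(Q^{-1})$ in absolute value.

For $v\notin S_0$, uniqueness of Whittaker functionals gives a factorization
\begin{equation}\label{eq:factor}
\Lambda_d(\mu,s,\phi_v\otimes\phi^v)=\frac{Z_{d_v}(\mu,s,\phi_v)}{Z_{d_v}(\mu,s,\phi_v^0)}\,\Lambda_d(\mu,s,\phi_v^0\otimes\phi^v).
\end{equation}

\begin{lemma}\label{lem:separate}
Let $S\supseteq S_0$ be finite, let $\phi_S\in\sigma_S$, and fix $s$ with $\Re s>7$. If $\Lambda(\mu,s,\phi_S\otimes\cdot)$ vanishes on $\sigma^S$, then so does every $\Lambda_d(\mu,s,\phi_S\otimes\cdot)$.
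\end{lemma}
\begin{proof}
Fix $d$ and a pure tensor $\phi^S=\bigotimes\phi_v$. Let $S'$ be a finite set disjoint from $S$. At each $v\in S'$, replace $\phi_v$ by $Z_{d_v}(\mu,s,\phi_v)\,e_{d_v}$. By \eqref{eq:dualbasis} and \eqref{eq:factor}, this leaves $\Lambda_{d'}$ unchanged if $d'_v=d_v$ for all $v\in S'$, and kills it otherwise. So the sum of $\Lambda_{d'}(\mu,s,\phi_S\otimes\phi^S)$ over the classes $d'$ of the first kind is zero. Now let $S'$ exhaust the places outside $S$. A nonsquare in $F$ is a nonsquare at infinitely many places, so by dominated convergence only the term $d'=d$ survives.
\end{proof}

\begin{lemma}\label{lem:test}
Let $S\supseteq S_0$ be finite, let $d\in\cD(\sigma)$, and fix $s_1$ with $\Re s_1>7$. There is $\phi_S\in\sigma_S$ such that
\begin{enumerate}
\item $\Lambda_d(\mu,s_1,\phi_S\otimes\phi^0)\neq0$;
\item $\Lambda_{d'}(\mu,s,\phi_S\otimes\cdot)=0$ for all $s$, unless $d'_v=d_v$ for all $v\in S$.
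\end{enumerate}
\end{lemma}
\begin{proof}
By local uniqueness, $W_d$ is the product of a nonzero functional $W_S$ on $\sigma_S$ and of local Whittaker functionals outside $S$. Choose $\phi_1$ with $W_S(\phi_1)\neq0$. Let $h\ge0$ be a smooth function on $F_S$ with $h(d)>0$, supported in a small neighborhood of $d$ inside $dF_S^{\times2}$. Put $\phi_S=(X_3(\hat h)\phi_1)^\sharp$, applying Lemma \ref{lem:sharp} at each place of $S$. The integrand of $\Lambda_{d'}$ then acquires the factor $h(d't_S^2)$, which gives (2).

For $d'=d$, the places in $S$ contribute
\[
\int_{F_S^\times}h(dt^2)\,W_S(\tilde t\phi_1)\,\mu(\tilde t)^{-1}|t|^{s_1-5}\,d^\times t.
\]
The integrand is supported near $\prod_{v\in S}\{\pm1\}$, and is invariant under this group by the choice of $\mu$. So the integral is nonzero if the support of $h$ is small enough. By \eqref{eq:unram}, the other places contribute an absolutely convergent product of nonzero factors.
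\end{proof}

\subsection{Functional equation}
By Proposition \ref{prop:constant},
\begin{equation}\label{eq:Mellin}
\Lambda(\mu,s,\phi)=\int_{F^\times\backslash\A^\times}\int_{[N_H]}\Psi_\phi(n\tilde t)\,\mu(\tilde t)^{-1}|t|^{s-1}\,dn\,d^\times t.
\end{equation}
In particular, $h\mapsto\Lambda(\mu,s,h\phi)$ lies in $I(\mu,-s)$. Given $\phi_S\in\sigma_S$, we may apply \cite{DM} to the group $\widetilde K_{H,S}$ and project the resulting test functions to $I(\mu_S^{-1})$. This gives finitely many smooth $f_j\in I(\mu_S^{-1})$ and $\phi_j\in\sigma_S$ such that
\begin{equation}\label{eq:DM}
\Lambda(\mu,s,\phi_S\otimes\phi^S)=\sum_j\Lambda(\mu,s,(f_j*\phi_j)\otimes\phi^S)\qquad\text{for all }s\text{ and }\phi^S.
\end{equation}

\begin{proposition}\label{prop:FE}
Let $\phi\in\sigma$.
\begin{enumerate}
\item For $f\in I(\mu^{-1})$, the function $\Lambda(\mu,s,f*\phi)$ continues meromorphically to $\C$. For $\Re s<-7$ it equals $\Lambda(\mu^*,-s,M(s)f*\phi)$.
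\item Let $\mathcal U\subseteq\C$ be open and bounded. Let $f(s)$ be a family such that $f(s)$ and $M(s)f(s)$ are holomorphic on $\mathcal U$ and bounded by $C_1$ on $\widetilde K_H$. Suppose that $|\Psi_\phi(h)|\le C_2\|h\|^{-M}$ on a Siegel set, with $M$ large in terms of $\mathcal U$. Then $\Lambda(\mu,s,f(s)*\phi)$ is holomorphic on $\mathcal U$. On compact subsets it is $O(C_1C_2)$, with a constant independent of $f$ and $\phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E(f,s)$ be the Eisenstein series on $\widetilde H(\A)$. Unfolding it and using \eqref{eq:Mellin} gives, for a suitable Haar measure,
\[
\Lambda(\mu,s,f*\phi)=\int_{[H]}\Psi_\phi(h)E(f,s)(h)\,dh.
\]
For $\widetilde K_H$-finite $f$, (1) follows from the continuation of $E$ and the identity $E(f,s)=E(M(s)f,-s)$. These hold on covering groups \cite[Chapter IV]{MW}.

Let $E^{\mathrm{tr}}$ be the truncation of $E$ at height $1$. The Maass--Selberg relation (loc.\ cit.) expresses $\langle E^{\mathrm{tr}}(f,s),E^{\mathrm{tr}}(f',s')\rangle$ in terms of the inner products on $K_H$ of $f$ and $M(s)f$ with $f'$ and $M(s')f'$, divided by $s\pm\bar s'$. The singularities along $s\pm\bar s'=0$ are removable. So, in the situation of (2), Cauchy's formula shows that $E^{\mathrm{tr}}(f(s),s)$ is holomorphic and has $L^2$-norm $O(C_1)$ on compact sets. The difference $E-E^{\mathrm{tr}}$ is given by the constant term, and is $O(C_1\|h\|^{O(1)})$ on a Siegel set. This proves (2) for $\widetilde K_H$-finite families.

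Finally, $M(s)$ is a meromorphic family of continuous operators on the smooth sections of a given level. The bound just proved thus allows us to pass to the limit in the expansion of $f$ into $\widetilde K_H$-types. Both statements follow for smooth sections.
\end{proof}

\section{Analysis of the nonvanishing set}\label{sec:proof}
By \eqref{eq:inclusion}, it suffices to prove Theorem A with $\cD(\sigma)$ in place of $\cD(\pi)$.

\subsection{Prescribed local components}
\begin{theorem}\label{thm:move}
Let $S\supseteq S_0$ be finite, let $v\notin S$, and let $a\in F_v^\times/F_v^{\times2}$. For every $d\in\cD(\sigma)$, there is $d'\in\cD(\sigma)$ which agrees with $d$ at all places of $S$ and has $d'_v=a$.
\end{theorem}
\begin{proof}
Suppose there is no such $d'$. Take $\phi_S$ as in Lemma \ref{lem:test}, and $f_j,\phi_j$ as in \eqref{eq:DM}. Put $S'=S\cup\{v\}$. By Lemma \ref{lem:test}(2), \eqref{eq:dualbasis} and \eqref{eq:factor}, we have
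\[
\Lambda(\mu,s,\phi_S\otimes(f_v*e_a)\otimes\phi')=0\qquad\text{for all }\phi'\in\sigma^{S'}.
\]
Put $\phi_S^*(s)=\sum_jM_S(s)f_j*\phi_j$. Proposition \ref{prop:FE} shows that for $\Re s<-9$, and for all sections $f'$ and vectors $\phi'$ away from $S'$,
\[
\Lambda\bigl(\mu^*,-s,\phi_S^*(s)\otimes(M_v(s)f_v*e_a)\otimes(M^{S'}(s)f'*\phi')\bigr)=0.
\]

Outside a countable set of such $s$, the operator $M_S(s)$ is regular, the operator $M^{S'}(s)$ is regular and bijective, and $\gamma_{b,a}(s)\neq0$ for all four classes $b$. The last assertion follows from Theorem \ref{thm:local}. Fix $s$ with these properties.

Given $\phi'$, we can choose $f'$ so that $M^{S'}(s)f'$ represents evaluation at $1$ on the sections with the same level as $\phi'$. Hence
\[
\Lambda\bigl(\mu^*,-s,\phi_S^*(s)\otimes(M_v(s)f_v*e_a)\otimes\phi'\bigr)=0\qquad\text{for all }\phi'\in\sigma^{S'}.
\]
By Lemma \ref{lem:separate}, each term of this series vanishes. By \eqref{eq:factor}, this means that for all $d'$ and $\phi'$,
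\[
\gamma_{d'_v,a}(s)\,\Lambda_{d'}(\mu^*,-s,\phi_S^*(s)\otimes\phi_v^0\otimes\phi')=0.
\]
The first factor is nonzero. Using \eqref{eq:factor} again, we conclude that $\Lambda(\mu^*,-s,\phi_S^*(s)\otimes\cdot)$ vanishes on all of $\sigma^S$.

We now apply the functional equation in the other direction. It shows that $\Lambda(\mu,s,\phi_S\otimes\cdot)$ vanishes on $\sigma^S$ for uncountably many $s$, and therefore for all $s$. By Lemma \ref{lem:separate}, we get $\Lambda_d(\mu,s_1,\phi_S\otimes\phi^0)=0$. This contradicts Lemma \ref{lem:test}(1).
\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Start from $1\in\cD(\sigma)$. For each $v\in S\setminus S_0$ in turn, apply Theorem \ref{thm:move} to the set $S\setminus\{v\}$ and the class $a_v$. This produces one $d$ with the required components. By enlarging $S$, we may also require $d$ to be ramified at any further prime. So there are infinitely many.
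\end{proof}

\subsection{Counting}
Fix two distinct classes $d_1,d_2\in\cD(\sigma)$. They exist by Theorem \ref{thm:move}.

\begin{theorem}\label{thm:effective}
There is a constant $C$ with the following property. For every sufficiently large prime $v$ which is inert in $F(\sqrt{d_1d_2})$, there is $d\in\cD(\sigma)$ which is ramified at $v$ and satisfies $\Nm(d)\le q^C$.
\end{theorem}
\begin{proof}
We first fix some data that do not depend on $v$. Apply Lemma \ref{lem:test} to $\mu^*$ and $d_i$ at $s_1=10$. Then impose the class of $d_i$ at enough further places, as in the proof of Lemma \ref{lem:separate}. We obtain a finite set $S\supseteq S_0$, vectors $\phi^{(i)}=\phi_S^{(i)}\otimes\phi^0$ for $i=1,2$, and a small closed disc $\Delta_-\subseteq\{\Re s<-9\}$ on which
\begin{equation}\label{eq:dominant}
\sum_{d\neq d_i}|\Lambda_d(\mu^*,-s,\phi^{(i)})|\le\tfrac12|\Lambda_{d_i}(\mu^*,-s,\phi^{(i)})|,\qquad|\Lambda_{d_i}(\mu^*,-s,\phi^{(i)})|\gg1.
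\end{equation}
Choose $f_{ij}$ and $\phi_{ij}$ representing $\phi_S^{(i)}$ as in \eqref{eq:DM}, for the character $\mu^*$.

The operator $M_S(s)M_S(-s)$ is a nonzero meromorphic scalar. Let $\kappa(s)$ be its product with the meromorphic scalar by which $M^S(s)$ acts on $f^0$. After shrinking $\Delta_-$, we may assume that $\kappa$ has no zeros on it. We may also assume that there is a bounded connected open set $\mathcal U$, containing $\Delta_-$ and a closed disc $\Delta_+\subseteq\{\Re s>9\}$, such that $\kappa(s)$ and $M_S(-s)$ have no poles on the closure of $\mathcal U$. All constants below may depend on these data.

Now let $v\notin S$ be a large inert prime, so that $d_1$ and $d_2$ represent the two unit classes at $v$. Suppose that no $d\in\cD(\sigma)$ ramified at $v$ has $\Nm(d)\le Q$, where $Q\ge1$. We must show that $Q\le q^{O(1)}$. Let $a$ be the class of $\varpi$, and put
\begin{align*}
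\mathbf f_{ij}(s)&=(1-\omega q^{-2s-1})\,M_S(-s)f_{ij}\otimes f_v\otimes f^0,\\
\mathcal Z_i(s)&=\sum_j\Lambda\bigl(\mu,s,\mathbf f_{ij}(s)*(\phi_{ij}\otimes e_a\otimes\phi^0)\bigr).
\end{align*}
By \eqref{eq:GK},
\begin{equation}\label{eq:Mf}
M(s)\mathbf f_{ij}(s)=\kappa(s)\,f_{ij}\otimes(1-\omega q^{-2s})M_v(s)f_v\otimes f^0.
\end{equation}
So $\mathbf f_{ij}(s)$ and $M(s)\mathbf f_{ij}(s)$ are holomorphic on $\mathcal U$ and bounded by $q^{O(1)}$. The vector $\phi_{ij}\otimes e_a\otimes\phi^0$ is a combination, of total mass $q^{O(1)}$, of translates of a fixed cusp form by elements of norm $q^{O(1)}$. Proposition \ref{prop:FE}(2) therefore shows that $\mathcal Z_i$ is holomorphic on $\mathcal U$, and that $\mathcal Z_i\ll q^{O(1)}$ on compact subsets.

On $\Delta_+$, only the classes with $d_v=a$ contribute to $\mathcal Z_i$, by \eqref{eq:dualbasis} and \eqref{eq:factor}. All of them have $\Nm(d)>Q$, so \eqref{eq:decay} gives $\mathcal Z_i\ll Q^{-1}$ there. We apply Hadamard's three circles theorem along a fixed chain of discs in $\mathcal U$. This gives $c>0$, independent of $v$, such that
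\begin{equation}\label{eq:small}
\mathcal Z_i(s)\ll q^{O(1)}Q^{-c}\qquad\text{for }s\in\Delta_-.
\end{equation}
We may assume $c\le1$.

On $\Delta_-$, the functional equation, \eqref{eq:Mf}, \eqref{eq:DM} and \eqref{eq:factor} give
\[
\mathcal Z_i(s)=\kappa(s)\sum_{d\in\cD(\sigma)}\rho_{d_v}(s)\,\Lambda_d(\mu^*,-s,\phi^{(i)}),\qquad\rho_b(s)\coloneqq\frac{\gamma_{b,a}(s)}{Z_b(\mu^*,-s,\phi_v^0)}.
\]
The classes ramified at $v$ have $\Nm(d)>Q$. By \eqref{eq:decay} and the upper bound in Theorem \ref{thm:local}, they contribute $O(q^{O(1)}Q^{-1})$.

For a given $s\in\Delta_-$, choose $i$ such that the class of $d_i$ at $v$ maximizes $|\rho_b(s)|$ among the two unit classes $b$. By \eqref{eq:dominant}, the sum over the classes unramified at $v$ is at least a constant multiple of this maximum in absolute value. Comparing with \eqref{eq:small}, we obtain
\[
\gamma_{1,a}(s)\ll q^{O(1)}Q^{-c}\qquad\text{for all }s\in\Delta_-.
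\]
The function $\gamma_{1,a}$ has period $2\pi i/\log q$. For large $q$, the vertical diameter of $\Delta_-$ contains a full period. The lower bound in Theorem \ref{thm:local} now gives $Q^c\ll q^{O(1)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem A(1)]
Let $Q$ be large, and put $P=Q^{1/C}$. By the Chebotarev density theorem, there are $\gg P/\log P$ primes $v$ which are inert in $F(\sqrt{d_1d_2})$ and satisfy $P^{1/2}\le q\le P$. By Theorem \ref{thm:effective}, each of them divides the conductor of some $d\in\cD(\sigma)$ with $\Nm(d)\le Q$. One such conductor is divisible by at most $2C$ of these primes. Hence
\[
\#\{d\in\cD(\sigma)\colon\Nm(d)\le Q\}\gg Q^{1/C}/\log Q,
\]
and any $\delta<1/C$ will do.
\end{proof}

\end{document}
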